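\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm,esint,enumerate}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}
\newtheorem*{openproblem}{Open Problem}

\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\BV}{\mathrm{BV}}
\DeclareMathOperator{\capa}{Cap}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\inte}{int}

\begin{document}
\title{Loewner spaces on which no doubling measure\\
supports a $(1,1)$-Poincar\'e inequality
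\footnote{{\bf 2020 Mathematics Subject Classification}: 30L10, 30L15, 46E36, 26B30.
\hfill\break {\it Keywords\,}: Poincar\'e inequality, Loewner space, quasisymmetric map,
conformal dimension, bounded variation, $1$-capacity}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $q\ge 1$ we construct a compact Ahlfors regular Loewner space that supports a
$(1,p)$-Poincar\'e inequality for all $p>q$, while no doubling measure on it supports a
$(1,q)$-Poincar\'e inequality. The obstruction persists in every quasisymmetric image of the same
Hausdorff dimension. In particular, a Loewner space need not be quasisymmetric to any Ahlfors
regular space with a $(1,1)$-Poincar\'e inequality. The proof uses a general rigidity theorem:
if a quasisymmetric map does not increase the Hausdorff dimension of a Loewner space, then the
space and its image have bi-Lipschitz equivalent weak tangents.
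\end{abstract}

\section{Introduction}

The fine theory of functions of bounded variation ($\BV$ functions) on a metric space rests on a
doubling measure and a $(1,1)$-Poincar\'e inequality; the terminology is explained in
Section~\ref{sec:def}. These hypotheses underlie the comparison of the $1$-capacity with Hausdorff
measure \cite{HaKi}, Lahti's theory of zero boundary values and variational capacities \cite{L},
and Federer's characterization of sets of finite perimeter \cite{LF}. They are also assumed when
surfaces are used to study quasiconformal maps, see \cite{JLS,LR}.

The natural setting of quasiconformal geometry, on the other hand, is a Loewner space \cite{HK}.
Such a space, of dimension $Q$, supports a $(1,p)$-Poincar\'e inequality for some $p<Q$ by \cite{KZ},
but not necessarily for $p=1$. Since the measure is often auxiliary, and the metric matters only up
to quasisymmetry, one may hope to reach $p=1$ by making a better choice of them. The theory for
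$p=1$ would then be available on every Loewner space.

The earlier examples known to us do not rule this out. If two Euclidean pieces are glued along a small
set, as in \cite[Theorem 6.15]{HK} and \cite[Section 6]{LR}, the inequality fails only near that set.
Huang and Bian \cite{HB}, answering Question 21 of \cite{HS}, recently found an Ahlfors regular
deformation of the Heisenberg group without a $(1,1)$-Poincar\'e inequality; this space is
quasisymmetric to one that has the inequality. The closest result is due to Schioppa \cite{Sch}, who
showed that the exponent need not improve under blow-up. There the metric and the measure are both
kept fixed.

In this paper we show that the exponent can be forced by the metric alone, and even by its
quasisymmetry class, as long as the dimension is not increased. For each integer $n\ge2$ and each
$1\le q<n$, we construct a compact Loewner space $X$ of dimension $n+1$ that supports a
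$(1,p)$-Poincar\'e inequality for all $p>q$ and has the following property:
\begin{quote}
\emph{If $Y$ is quasisymmetric to $X$ and some doubling measure on $Y$ supports a
$(1,q)$-Poincar\'e inequality, then $\dim_H Y>\dim_H X$.}
\end{quote}
This is Theorem~\ref{thm:main}. It implies that no doubling measure on $X$ supports a
$(1,q)$-Poincar\'e inequality, and that no Ahlfors regular quasisymmetric image of $X$ does.
Thus the class of metric spaces that carry a doubling measure with a $(1,p)$-Poincar\'e inequality
increases strictly with $p$. We do not decide what happens for images of larger dimension equipped
with measures that are not Ahlfors regular.

To handle changes of the metric we prove a result about arbitrary Loewner spaces,
Theorem~\ref{thm:rigid}. By Tyson's theorem \cite{T}, a quasisymmetric map cannot decrease the
Hausdorff dimension of such a space. We show that if the dimension does not increase either, then the
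map has a bi-Lipschitz weak tangent. No regularity of the image is assumed.

Our spaces are built by Laakso's method \cite{Laa} of joining sheets through wormholes at all scales.
The sheets are $n$-dimensional, and the wormholes have zero $q$-capacity in them. A measure with a
$(1,q)$-Poincar\'e inequality would have to concentrate near the wormholes at every scale. The theorem
of De Philippis, Marchese, and Rindler \cite{DMR} on Cheeger's conjecture prevents this.

\section{Definitions and notation}\label{sec:def}

Here we fix the terminology and state the known results that will be used.

Balls $B(x,r)$ are open. A Borel measure $\mu$ on a metric space $(X,d)$ is \emph{doubling} if
$0<\mu(B(x,2r))\le C\mu(B(x,r))<\infty$ for all balls. It is \emph{Ahlfors $Q$-regular} if
$\mu(B(x,r))$ is comparable to $r^Q$ for $0<r<\diam X$. A metric space is doubling if each ball can
be covered by a bounded number of balls of half the radius. Hausdorff dimension is denoted by
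$\dim_H$, and the Lebesgue measure of $A\subset\R^n$ by $|A|$. The letters $c$ and $C$ denote positive
constants whose values may change.

A Borel function $g\ge0$ is an \emph{upper gradient} of $u$ if $|u(x)-u(y)|\le\int_\gamma g\,ds$ for
each rectifiable curve $\gamma$ with end points $x,y$. It is a \emph{$p$-weak upper gradient} if
this holds outside a curve family of zero $p$-modulus. If $u$ is Lipschitz, then
\[
\Lip u(x):=\limsup_{y\to x}\frac{|u(y)-u(x)|}{d(x,y)}
\]
is an upper gradient of $u$. For $1\le p<\infty$, we say that $\mu$ supports a
\emph{$(1,p)$-Poincar\'e inequality} if there are $C,\lambda\ge1$ such that
\begin{equation}\label{eq:PI}
\fint_{B(x,r)}|u-u_{B(x,r)}|\,d\mu\le Cr\left(\fint_{B(x,\lambda r)}g^p\,d\mu\right)^{1/p}
\end{equation}
for all balls, all locally integrable $u$, and all upper gradients $g$ of $u$. Here $u_B$ is the mean
of $u$ over $B$.

A \emph{$p$-PI space} is a complete metric space with more than one point, together with a doubling
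measure that supports \eqref{eq:PI}. Such a space is proper and connected, and \eqref{eq:PI} also
holds for $p$-weak upper gradients in a neighborhood of the larger ball, see \cite[Chapter 4]{BB}.
For a doubling measure on a complete space, it suffices to check \eqref{eq:PI} for Lipschitz $u$ and
$g=\Lip u$, see \cite[Theorem 2]{K}. By a \emph{$Q$-Loewner space}, $Q>1$, we mean an Ahlfors
$Q$-regular $Q$-PI space; the equivalence with the Loewner condition is proved in \cite{HK}.

A \emph{chart} in $(X,d,\mu)$ consists of a Borel set $U$ and a Lipschitz map
$\varphi\colon X\to\R^k$ with the following property. For each Lipschitz function $u$ and a.e.\
$x\in U$, there is a unique linear map $Du(x)\colon\R^k\to\R$ with
$\Lip(u-Du(x)\circ\varphi)(x)=0$. The first assertion below is due to Cheeger \cite{C}. The second
is the main theorem of \cite{DMR}, which builds on \cite{DR}.

\begin{theorem}\label{thm:charts}
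A $p$-PI space $(X,d,\mu)$ is covered, up to a null set, by countably many charts. For every chart
$(U,\varphi)$, the push-forward $\varphi_*(\mu|_U)$ is absolutely continuous with respect to
Lebesgue measure.
\end{theorem}

A homeomorphism $f\colon(X,d)\to(Y,\rho)$ is \emph{$\eta$-quasisymmetric}, where $\eta$ is a
homeomorphism of $[0,\infty)$, if
\[
\frac{\rho(f(x),f(y))}{\rho(f(x),f(z))}\le\eta\left(\frac{d(x,y)}{d(x,z)}\right)
\quad\textrm{whenever }x\ne z.
\]
Quasisymmetric maps preserve completeness and the doubling property of the space, see
\cite[Chapter 10]{Hei}. We write
\[
L_f(x,r):=\diam f(B(x,r)).
\]
Suppose that $X$ is connected and $0<r<\diam X$. Then some point lies at distance $r/2$ from $x$,
and the definition gives
\begin{equation}\label{eq:qs1}
L_f(x,tr)\le2\eta(2t)L_f(x,r)\quad\textrm{for all }t>0,
\end{equation}
as well as
\begin{equation}\label{eq:qs2}
L_f(x,r)\le2\eta(4)\rho(f(x),f(y))\quad\textrm{whenever }d(x,y)\ge r/4.
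\end{equation}
By \eqref{eq:qs2}, the set $f(B(x,r))$ contains the ball $B(f(x),L_f(x,r)/2\eta(4))$.

We use Tyson's theorem in the following form, see \cite{T} or \cite[Theorem 15.10]{Hei}.

\begin{theorem}\label{thm:tyson}
Every quasisymmetric image of a compact $Q$-Loewner space has Hausdorff dimension at least $Q$.
\end{theorem}

A \emph{weak tangent} of a complete doubling space $X$ is a complete pointed Gromov--Hausdorff
limit of spaces $(X,d/r_i,x_i)$, where $x_i\in X$ and $r_i\to0$. Every such sequence has a
convergent subsequence. By a diagonal argument, a weak tangent of a weak tangent of $X$ is a weak
tangent of $X$. For part (1) below, see \cite[Theorem 3]{K}. Part (2) is the standard consequence of
the Arzel\`a--Ascoli theorem used, for example, in \cite{KL}.

\begin{proposition}\label{prop:tangents}
\begin{enumerate}[{(1)}]
\item Every weak tangent of a $p$-PI space carries a measure that makes it a $p$-PI space. If the
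original measure is Ahlfors $Q$-regular, so is the new one.
\item Let $X$ be complete, doubling, and connected, and let $f\colon X\to Y$ be
$\eta$-quasisymmetric. Let $(x_i)$ be bounded and let $r_i\to0$. Along a subsequence, the spaces
$(X,d/r_i,x_i)$ and $(Y,\rho/L_f(x_i,r_i),f(x_i))$ converge to weak tangents $X'$ and $Y'$, and $f$
converges to an $\eta$-quasisymmetric homeomorphism $f'\colon X'\to Y'$.
\end{enumerate}
\end{proposition}

\section{Quasisymmetric images of Loewner spaces}

This section deals with quasisymmetric maps that do not increase the Hausdorff dimension.
We begin by finding balls in which the map satisfies a packing estimate over many scales.

\begin{lemma}\label{lem:packing}
Let $X$ be complete, doubling, and connected, and let $f\colon X\to Y$ be quasisymmetric with
$\dim_HY\le Q$. Let $x_0\in X$ and $0<r_0<\diam X/4$. Then for each integer $i\ge2$ there is a ball
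$B(x_i,r_i)\subset B(x_0,r_0)$, with $r_i\le r_0/i$, such that
\begin{equation}\label{eq:packing}
\sum_jL_f(y_j,r)^Q\le2L_f(x_i,r_i)^Q
\end{equation}
whenever $r_i/i\le r\le r_i/2$ and the balls $B(y_j,r)\subset B(x_i,r_i)$ are pairwise disjoint.
\end{lemma}

\begin{proof}
Suppose that this fails for some $i$, and write $L(B):=\diam f(B)$. Each ball $B\subset B(x_0,r_0)$
of radius $R\le r_0/i$ then contains finitely many disjoint balls $B_j$, with a common radius in
$[R/i,R/2]$, such that
\[
\sum_jL(B_j)^Q>2L(B)^Q.
\]
Call these the children of $B$. By \eqref{eq:qs1} we have $L(B_j)\ge aL(B)$, where $a\in(0,1)$
depends only on $\eta$ and $i$. Choose $s>Q$ with $a^{s-Q}\ge1/2$. Then
$\sum_jL(B_j)^s\ge L(B)^s$.

Consider the tree of descendants of $B_0:=B(x_0,r_0/i)$. Give $B_0$ mass one, and divide the mass of
each ball among its children in proportion to $L(B_j)^s$. By induction, a ball $B$ in the tree has
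mass at most $(L(B)/L(B_0))^s$. This defines a probability measure on the set of infinite branches.
The closed balls along a branch shrink to a point of $X$. Sending the branch to the image of that
point under $f$, we obtain a Borel probability measure $\sigma$ on $Y$.

Let $y\in Y$ and $0<t<L(B_0)$. On each branch, select the first ball $B$ with $L(B)\le t$. The
selected balls are pairwise disjoint and satisfy $L(B)>at$. By \eqref{eq:qs2}, their images contain
pairwise disjoint balls of radius $ct$. As $Y$ is doubling, only a bounded number of these images
have closures meeting $B(y,t)$. Hence $\sigma(B(y,t))\le Ct^s$. The mass distribution principle gives
$\dim_HY\ge s>Q$, a contradiction.
\end{proof}

Now we prove the rigidity theorem.

\begin{theorem}\label{thm:rigid}
Let $X$ be a $Q$-Loewner space and let $f\colon X\to Y$ be a quasisymmetric homeomorphism.
If $\dim_HY\le Q$, then some weak tangent of $X$ is bi-Lipschitz equivalent to some weak tangent
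of $Y$.
\end{theorem}

\begin{proof}
Apply Proposition~\ref{prop:tangents} to the balls given by Lemma~\ref{lem:packing}. We obtain a
$Q$-Loewner space $(X',d',\mu')$ with base point $x'$, a space $(Y',\rho')$, and a quasisymmetric
homeomorphism $F\colon X'\to Y'$. Put $\Omega:=B(x',1/2)$ and
\[
g_k(y):=2^kL_F(y,2^{-k}),\qquad G(y):=\liminf_{k\to\infty}g_k(y).
\]
The functions $g_k$ are lower semicontinuous, so $G$ is Borel.

\emph{Step 1: the functions $g_k$, $k\ge3$, are bounded in $L^Q(\Omega)$.}
Let $r=2^{-k}$, and let $\{y_j\}$ be a maximal $3r$-separated subset of $\Omega$. It is finite.
Choose any $a_j,b_j\in B(y_j,r)$, and approximate the points $y_j,a_j,b_j$ in the spaces
$(X,d/r_i)$. For large $i$, the balls of $d$-radius $rr_i$ around the approximations of the $y_j$
are disjoint, lie in $B(x_i,r_i)$, and contain the approximations of $a_j$ and $b_j$. Thus
\eqref{eq:packing} gives $\sum_j\rho'(F(a_j),F(b_j))^Q\le2$ in the limit, and so
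\[
\sum_jL_F(y_j,r)^Q\le2.
\]
The balls $B(y_j,3r)$ cover $\Omega$. For $y\in B(y_j,3r)$ we have $L_F(y,r)\le CL_F(y_j,r)$ by
\eqref{eq:qs1}. Ahlfors regularity now yields $\int_\Omega g_k^Q\,d\mu'\le C$. By Fatou's lemma,
$G\in L^Q(\Omega)$.

\emph{Step 2: for $Q$-almost every curve $\gamma$ in $\Omega$, with end points $a$ and $b$,}
\begin{equation}\label{eq:ug}
\rho'(F(a),F(b))\le2\int_\gamma G\,ds.
\end{equation}
A curve of length at least $2^{-k}$ can be divided into pieces with lengths in $[2^{-k-2},2^{-k-1}]$.
The images of the end points of a piece are at distance at most $2^{-k}g_k(y)$, for every point $y$
of the piece. Summing over the pieces, we get $\rho'(F(a),F(b))\le4\int_\gamma g_k\,ds$.

By Step 1 and Mazur's lemma, suitable convex combinations of the tails of $(g_k)$ converge in
$L^Q(\Omega)$ to a Borel function $h$. By Fuglede's lemma, for $Q$-almost every $\gamma$ we have
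$\int_\gamma h\,ds<\infty$, and the last estimate holds with $h$ in place of $g_k$ on every subcurve.
For such a curve, parametrized by arc length, $F\circ\gamma$ is absolutely continuous. Wherever its
metric speed exists, the speed equals
\[
\lim_{k\to\infty}2^{k+1}\rho'\big(F(\gamma(t+2^{-k-1})),F(\gamma(t))\big)\le2G(\gamma(t)).
\]
Integration gives \eqref{eq:ug}.

\emph{Step 3: if $B(y,2\lambda r)\subset\Omega$, then}
\begin{equation}\label{eq:osc}
\frac{L_F(y,r)}{r}\le C\left(\fint_{B(y,\lambda r)}G^Q\,d\mu'\right)^{1/Q}.
\end{equation}
Let $u:=\rho'(F(\cdot),F(y))$. By \eqref{eq:ug}, $2G$ is a $Q$-weak upper gradient of $u$ in $\Omega$.
Choose $y'$ with $d'(y,y')=r/2$. By \eqref{eq:qs2}, we have $u\ge c_0L_F(y,r)$ in $B(y',r/4)$, where
$c_0:=1/2\eta(4)$. By \eqref{eq:qs1}, we have $u\le c_0L_F(y,r)/2$ in $B(y,\eps r)$ for some
$\eps\in(0,1)$ depending only on $\eta$. Both balls lie in $B(y,r)$ and have measure comparable to
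that of $B(y,r)$. So the mean oscillation of $u$ over $B(y,r)$ is at least $cL_F(y,r)$, and
\eqref{eq:osc} follows from \eqref{eq:PI}.

\emph{Step 4: a second blow-up.}
Since $F$ is injective, \eqref{eq:osc} shows that $G>0$ in a subset of $\Omega$ of positive measure.
It also shows that $\limsup_kg_k<\infty$ at every Lebesgue point of $G^Q$. Hence for some $M\ge1$ the
set
\[
E:=\{y\in\Omega:\,M^{-1}\le g_k(y)\le M\textrm{ for all }k\ge M\}
\]
has positive measure. Let $x\in E$ be a density point of $E$, and fix $R>1$. When $t$ is small enough,
every ball $B(y,r)$ with $y\in B(x,Rt)$ and $t/R\le r\le4Rt$ meets $E$. By \eqref{eq:qs1}, $L_F(y,r)$
is then comparable to $r$, with constants independent of $R$ and $t$. Taking $r=2d'(y,y')$ and using
\eqref{eq:qs2}, we get
\[
C^{-1}d'(y,y')\le\rho'(F(y),F(y'))\le Cd'(y,y')
\]
for all $y,y'\in B(x,Rt)$ with $d'(y,y')\ge t/R$. Moreover, $L_F(x,t)$ is comparable to $t$.

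Apply Proposition~\ref{prop:tangents}(2) to $F$ at the point $x$, with radii $t\to0$. As $R$ was
arbitrary, the limit homeomorphism is bi-Lipschitz. Its domain and range are weak tangents of $X'$
and $Y'$, and therefore of $X$ and $Y$.
\end{proof}

\begin{remark}
When $Y$ is Ahlfors $Q$-regular, the Sobolev regularity in Steps 1--3 is classical, see
\cite{HK,HKST}. A related blow-up argument appears in \cite{DE}. The use of a stopping time to
deduce a gain in dimension from a gain at every location goes back at least to Bishop and Jones
\cite{BJ}. The point of Theorem~\ref{thm:rigid} is that only the Hausdorff dimension of $Y$ is
restricted. For example, a quasisymmetric image of a Carnot group of dimension $Q>1$ either has
dimension greater than $Q$, or has a weak tangent bi-Lipschitz equivalent to the group.
\end{remark}

\section{The spaces $X_{n,q}$}

We now construct the spaces and prove their Poincar\'e inequalities. Fix an integer $n\ge2$ and a
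number $1\le q<n$. In $\R^n$, distances and lengths are measured in the maximum norm. Put
$I:=[0,1]^n$ and
\[
R(x,r):=\{y\in I:\,|y-x|\le r\}.
\]
Dyadic cubes are closed and contained in $I$.

First we define the wormholes. Let $\theta:=(q-1)/(n-1)\in[0,1)$ and
\[
s(k):=\left\lfloor\theta k+(1-\theta)(\sqrt{k+1}-1)\right\rfloor,\qquad k=0,1,2,\ldots.
\]
The increments of $s$ are $0$ or $1$, and
\begin{equation}\label{eq:s}
s(m+l)-s(m)\le\theta l+\sqrt l+1,\qquad \lim_{l\to\infty}(s(l)-\theta l)=\infty.
\end{equation}
Call $k\ge1$ \emph{free} if $s(k)=s(k-1)$, and put
\[
K:=\Big\{\sum_{k\textrm{ free}}a_k2^{-k}:\,a_k\in\{0,1\}\Big\},\qquad
W:=\{1/2\}\times K^{n-1}\subset I.
\]
For $j\ge1$, each dyadic cube of side $2^{1-j}$ is the image of $I$ under a translation and a
dilation. Let $W_j$ be the union of the corresponding copies of $W$. The first coordinate of a point
of $W_j$ is an odd multiple of $2^{-j}$. Thus the compact sets $W_j$ are pairwise disjoint. Also,
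$\dist(x,W_j)\le2^{1-j}$ for all $x\in I$.

The next two lemmas say that the wormholes are small for the exponent $q$, but large for every
$p>q$. Put
\[
N_{j,l}:=\{x\in I:\,\dist(x,W_j)\le2^{1-j-l}\}.
\]

\begin{lemma}\label{lem:thin}
There are numbers $\eps_l\to0$ such that for all $x\in I$, $A\ge1$, and $j,l\ge1$,
\[
|N_{j,l}\cap R(x,A2^{-j})|\le C(A,n)\,2^{-nj}\,2^{-ql}\eps_l.
\]
\end{lemma}

\begin{proof}
The set $W$ is covered by $2^{(n-1)(l-s(l))}$ cubes of side $2^{-l}$. So its closed
$2^{-l}$-neighborhood has measure at most
\[
3^n2^{-l-(n-1)s(l)}=2^{-ql}\eps_l,\qquad\textrm{where }\eps_l:=3^n2^{-(n-1)(s(l)-\theta l)}.
\]
By \eqref{eq:s}, $\eps_l\to0$. Only a bounded number of the copies of $W$ in $W_j$ come within
distance $2^{-j}$ of $R(x,A2^{-j})$, and the claim follows by scaling.
\end{proof}

\begin{lemma}\label{lem:fat}
Let $p>q$. Suppose that either
\begin{enumerate}[{(a)}]
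\item $k=j-1$ and $R$ is a dyadic cube of side $2^{-k}$, or
\item $k\ge j$ and $R=R(x,2^{1-k})$, where $R(x,2^{-k})$ meets $W_j$.
\end{enumerate}
Then every Lipschitz function $v$ on $R$ that vanishes on $W_j\cap R$ satisfies
\[
\fint_R|v|\,dx\le C(n,p,q)\,2^{-k}\left(\fint_R|\nabla v|^p\,dx\right)^{1/p}.
\]
\end{lemma}

\begin{proof}
Put $m:=k-j+1$. In case (a), let $P$ be the copy of $W$ in $R$. In case (b), choose
$w\in W_j\cap R(x,2^{-k})$ and a copy of $W$ containing $w$. Let $P$ consist of the points of that
copy having the same first $m$ digits as $w$ in each factor $K$. In both cases $P\subset W_j\cap R$.

Choosing the remaining free digits independently and uniformly, we obtain a probability measure
$\sigma$ on $P$. A cube of radius $2^{-k-l}$ meets at most $4^{n-1}$ of the pieces of $P$ determined
by $m+l$ digits. Each piece has mass $2^{-(n-1)(l-s(m+l)+s(m))}$. Since $(n-1)(1-\theta)=n-q$,
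\eqref{eq:s} gives
\begin{equation}\label{eq:frostman}
\sigma(R(y,2^{-k-l}))\le C2^{-(n-q)l+n\sqrt l}\quad\textrm{for all }y\in I,\ l\ge0.
\end{equation}

The sides of the box $R$ are comparable to $2^{-k}$. For $y\in P$, the usual potential estimate
\cite[Lemma 7.16]{GT} yields
\begin{align*}
|v_R|=|v(y)-v_R|
&\le C\int_R\frac{|\nabla v(x)|}{|x-y|^{n-1}}\,dx\\
&\le C2^{-k}\fint_R|\nabla v|\,dx
+C\sum_{l=0}^\infty t_l^{1-n}\int_{R\cap R(y,t_l)}|\nabla v|\,dx,
\end{align*}
where $t_l:=2^{-k-l}$. Integrate with respect to $\sigma$. By H\"older's inequality, Fubini's theorem,
and \eqref{eq:frostman}, the term with index $l$ contributes at most
\begin{align*}
&Ct_l^{1-n/p}\left(2^{-(n-q)l+n\sqrt l}\int_R|\nabla v|^p\,dx\right)^{1/p}\\
&\qquad\le C2^{-k}\,2^{-(1-q/p)l+n\sqrt l/p}\left(\fint_R|\nabla v|^p\,dx\right)^{1/p}.
\end{align*}
These bounds are summable because $p>q$. Together with the Euclidean Poincar\'e inequality for
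$v-v_R$, this proves the lemma.
\end{proof}

Let $\Sigma:=\{0,1\}^{\N}$, with coordinates indexed by $j\ge1$ and with the uniform product
measure $\beta$.

\begin{definition}
For $(x,\omega),(y,\omega')\in I\times\Sigma$, let $d((x,\omega),(y,\omega'))$ be the infimum of the
lengths of the curves in $I$, possibly constant, that join $x$ to $y$ and meet $W_j$ for every $j$
with $\omega_j\ne\omega'_j$. Let $X=X_{n,q}$ be the metric space obtained by identifying points at
distance zero. Let $\mu$ be the push-forward to $X$ of the product of Lebesgue measure and $\beta$.
\end{definition}

The triangle inequality follows by concatenating curves. We describe subsets of $X$ by means of
$I\times\Sigma$. The projection $\pi(x,\omega):=x$ is $1$-Lipschitz, and each \emph{sheet}
$I\times\{\omega\}$ is an isometric copy of $I$. Clearly
\begin{equation}\label{eq:lower}
d((x,\omega),(y,\omega'))\ge\dist(x,W_j)\quad\textrm{if }\omega_j\ne\omega_j'.
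\end{equation}
Adding to a segment one loop for each $j>k$, of length at most $2^{2-j}$ and visiting $W_j$, we get
\begin{equation}\label{eq:upper}
d((x,\omega),(y,\omega'))\le|x-y|+2^{2-k}\quad\textrm{if }\omega_j=\omega_j'\textrm{ for all }j\le k.
\end{equation}
Hence $X$ is a continuous image of $I\times\Sigma$, and so it is compact. A curve as in the
definition lifts to a curve of the same length in $X$: for each relevant $j$, change the $j$th
coordinate of $\omega$ at one time when the curve is in $W_j$. Thus $X$ is a compact length space,
and so it is geodesic.

\begin{proposition}\label{prop:PI}
The measure $\mu$ is Ahlfors $(n+1)$-regular and supports a $(1,p)$-Poincar\'e inequality for every
$p>q$. In particular, $X$ is an $(n+1)$-Loewner space.
\end{proposition}

\begin{proof}
Fix $z=(x,\omega^0)$ and an integer $k\ge0$. Put $R:=R(x,2^{-k})$, $R':=R(x,2^{1-k})$, and
\[
J:=\{j\le k:\,W_j\cap R\ne\emptyset\}.
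\]
The first coordinates of points of $R$ include at most three multiples of $2^{-k}$, so $J$ has at
most three elements. Let $\Sigma'$ consist of those $\omega$ that agree with $\omega^0$ at all
$j\le k$ with $j\notin J$. From the definition of $d$ and \eqref{eq:upper},
\begin{equation}\label{eq:boxes}
B(z,2^{-k})\subset R\times\Sigma'\subset R'\times\Sigma'\subset B(z,13\cdot2^{-k}).
\end{equation}
Both products have measure comparable to $2^{-(n+1)k}$, and for $k=0$ they are all of $X$. This
proves Ahlfors regularity.

Let $u$ be Lipschitz on $X$, and put $g:=\Lip u$ and $u^\omega:=u(\cdot,\omega)$. Then
$|\nabla u^\omega|\le Cg(\cdot,\omega)$ a.e.\ in $I$. Define
\[
a(\omega):=\left(\fint_{R'}g(y,\omega)^p\,dy\right)^{1/p},\qquad
F(\omega):=\fint_Ru^\omega\,dy.
\]
By the Euclidean Poincar\'e inequality,
\begin{equation}\label{eq:sheet}
\fint_R|u^\omega-F(\omega)|\,dy\le C2^{-k}a(\omega).
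\end{equation}

Let $\tau_j\omega$ be obtained from $\omega$ by changing the $j$th coordinate. The function
$v:=u^\omega-u^{\tau_j\omega}$ vanishes on $W_j$. If $j\in J$, apply Lemma~\ref{lem:fat}(b) to $v$ in
$R'$. If $j>k$, apply Lemma~\ref{lem:fat}(a) in each dyadic cube of side $2^{1-j}$ that meets $R$.
These cubes lie in $R'$, so we can sum the estimates using H\"older's inequality. In either case,
\[
|F(\omega)-F(\tau_j\omega)|\le C2^{-\max\{j,k\}}\big(a(\omega)+a(\tau_j\omega)\big).
\]
The function $F$ is continuous. Averaging it over one coordinate at a time, we obtain
\[
\fint_{\Sigma'}|F-F_{\Sigma'}|\,d\beta
\le\sum_{j\in J\textrm{ or }j>k}\fint_{\Sigma'}|F-F\circ\tau_j|\,d\beta
\le C2^{-k}\fint_{\Sigma'}a\,d\beta.
\]
Combining this with \eqref{eq:sheet} and H\"older's inequality gives
\[
\fint_{R\times\Sigma'}|u-F_{\Sigma'}|\,d\mu
\le C2^{-k}\left(\fint_{R'\times\Sigma'}g^p\,d\mu\right)^{1/p}.
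\]
By \eqref{eq:boxes} and Ahlfors regularity, \eqref{eq:PI} follows. As $q<n+1$, we may take $p=n+1$.
\end{proof}

The geometry of $X$ survives in all its weak tangents.

\begin{lemma}\label{lem:similar}
Every weak tangent of $X$ contains an open ball that is, up to scaling, isometric to an open ball
of $X$.
\end{lemma}

\begin{proof}
Let $o\in X$ be a point projecting to the center of $I$, and let $O:=B(o,1/8)$. Given
$z=(x,\omega^0)$ and $k\ge1$, choose a dyadic cube $T=b+2^{-k}I$ containing $x$, and define
\[
\Phi(y,\omega):=\big(b+2^{-k}y,\ (\omega^0_1,\ldots,\omega^0_k,\omega_1,\omega_2,\ldots)\big).
\]
The interior of $T$ does not meet $W_1,\ldots,W_k$, and in it the set $W_{k+j}$ coincides with
$b+2^{-k}W_j$. Curves of length less than $1/4$ starting in $\pi(O)$ stay in the interior of $I$.
It follows that $\Phi$ maps $O$ onto $B(\Phi(o),2^{-k}/8)$ and multiplies distances by $2^{-k}$.
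By \eqref{eq:upper}, $d(z,\Phi(o))\le5\cdot2^{-k}$.

Now suppose that $(X,d/r_i,z_i)$ converges. Construct maps $\Phi_i$ as above, with $z=z_i$ and
$r_i/2<2^{-k}\le r_i$. They are similarities from $O$ onto open balls of the rescaled spaces, with
ratios in $[1/2,1]$ and with centers at bounded distance from the base points. Since closed balls
in $O$ of radius less than $1/8$ around $o$ are compact, a subsequence converges to a similarity
from $O$ onto an open ball of the limit space.
\end{proof}

\section{Failure of the Poincar\'e inequality}

Finally we turn to arbitrary doubling measures, with $X=X_{n,q}$ as before. We will use the test
functions
\[
u_{j,l}(x,\omega):=\omega_j\min\{1,\,2^{j+l-1}\dist(x,W_j)\}.
\]
By \eqref{eq:lower}, $u_{j,l}$ is well defined and $2^{j+l-1}$-Lipschitz on $X$, and it is locally
constant outside the closed set $\pi^{-1}(N_{j,l})$. Thus
\begin{equation}\label{eq:test}
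\Lip u_{j,l}\le2^{j+l-1}\chi_{\pi^{-1}(N_{j,l})}.
\end{equation}

\begin{proposition}\label{prop:obstruction}
No nonempty open subset of a $q$-PI space is bi-Lipschitz equivalent to an open subset of $X$.
\end{proposition}

\begin{proof}
Suppose that $(Z,\rho,\nu)$ is a $q$-PI space containing such a set. Shrinking the set, we can assume
that it corresponds to
\[
V:=(\inte T)\times\Sigma_0\subset X,
\]
where $T$ is a dyadic cube of side $2^{-k}$ and $\Sigma_0$ is obtained by fixing the first $k$
coordinates. This set is open in $X$ because $\inte T$ does not meet $W_1,\ldots,W_k$. We regard $V$
as an open subset of both $X$ and $Z$, on which $L^{-1}d\le\rho\le Ld$. Lipschitz functions on $V$
will be extended to Lipschitz functions on $Z$. Let
\[
\kappa:=\pi_*(\nu|_V),
\]
which is a finite nonzero measure on $\inte T$.

\emph{Step 1: $\kappa$ is absolutely continuous.}
Let $(U,\varphi)$ be one of the charts of $Z$ given by Theorem~\ref{thm:charts}, with $\varphi$ taking
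values in $\R^m$. At $\nu$-a.e.\ $z\in U\cap V$, the map $\pi$ has a differential
$D\pi(z)\colon\R^m\to\R^n$. Every point of $V$ lies on a sheet, so $\Lip(\xi\cdot\pi)(z)>0$ for every
$\xi\in\R^n\setminus\{0\}$. Therefore $D\pi(z)$ is surjective.

Up to a null set, we can now divide $U\cap V$ into finitely many Borel sets $U'$ with the following
property. On $U'$, a map $\psi$ consisting of $\pi$ and a fixed choice of $m-n$ components of
$\varphi$ has invertible differential with respect to $\varphi$. Then $(U',\psi)$ is also a chart.
By Theorem~\ref{thm:charts}, $\psi_*(\nu|_{U'})$ is absolutely continuous, and hence so is its marginal
$\pi_*(\nu|_{U'})$. Summing over the sets $U'$ and the charts, we get $d\kappa=w\,dx$ for some
$w\in L^1$.

Fix a Lebesgue point $x_0\in\inte T$ of $w$ with $w(x_0)>0$.

\emph{Step 2: there are constants $A,C$ such that for each $l\ge2$ and all large $j$,}
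\begin{equation}\label{eq:concentration}
\kappa(R(x_0,2^{-j}))\le C2^{ql}\,\kappa\big(N_{j,l}\cap R(x_0,A2^{-j})\big).
\end{equation}
Let $V_j:=V\cap\pi^{-1}(R(x_0,2^{-j}))$. For large $j$ these sets lie in a fixed compact subset of $V$.
So for large $j$, all the balls used below lie in $V$, whether they are taken in $X$ or in $Z$.

Let $z=(x,\omega)\in V_j$. Choose $y\in I$ such that $|y-x|\le2^{-j}$ and the first coordinate of $y$
is a multiple of $2^{1-j}$. Then $\dist(y,W_j)\ge2^{-j}$. For $e\in\{0,1\}$, let $z_e$ be the point
obtained from $(y,\omega)$ by setting $\omega_j$ equal to $e$. By \eqref{eq:upper} we have
$d(z,z_e)\le9\cdot2^{-j}$. By \eqref{eq:lower} we have $u_{j,l}=e$ in the ball $B_d(z_e,2^{-j-1})$.

The ball $B_\rho(z,10L2^{-j})$ thus contains two $\rho$-balls of radius $2^{-j-1}/L$ on which $u_{j,l}$
takes the values $0$ and $1$, respectively. As $\nu$ is doubling, the mean oscillation of $u_{j,l}$
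over this ball is at least a constant $c>0$ independent of $z$, $j$, and $l$. The
$(1,q)$-Poincar\'e inequality, \eqref{eq:test}, and the doubling property now give
\[
\nu(B_\rho(z,2^{-j}))\le C2^{ql}\,\nu\big(B_\rho(z,10\lambda L2^{-j})\cap\pi^{-1}(N_{j,l})\big).
\]
Sum this over a maximal $2^{-j}$-separated subset of $(V_j,\rho)$. The balls on the left cover $V_j$.
The balls on the right have bounded overlap and project into $R(x_0,A2^{-j})$, where
$A:=1+10\lambda L^2$. This proves \eqref{eq:concentration}.

\emph{Step 3: conclusion.}
Fix $l$. Since $x_0$ is a Lebesgue point, as $j\to\infty$ we have
\[
\kappa(R(x_0,2^{-j}))=2^n2^{-nj}w(x_0)+o(2^{-nj}).
\]
By Lemma~\ref{lem:thin}, also
\[
\kappa\big(N_{j,l}\cap R(x_0,A2^{-j})\big)\le C2^{-nj}2^{-ql}\eps_l\,w(x_0)+o(2^{-nj}).
\]
Inserting these in \eqref{eq:concentration} and letting $j\to\infty$, we get
$w(x_0)\le C\eps_lw(x_0)$ with $C$ independent of $l$. This is impossible, since $w(x_0)>0$ and
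$\eps_l\to0$.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{thm:main}
Let $n\ge2$ be an integer and let $1\le q<n$. Then $X=X_{n,q}$ is a compact geodesic
$(n+1)$-Loewner space that supports a $(1,p)$-Poincar\'e inequality for every $p>q$, and the
following hold:
\begin{enumerate}[{(1)}]
\item No doubling measure on $X$ supports a $(1,q)$-Poincar\'e inequality.
\item If $Y$ is quasisymmetric to $X$ and some doubling measure on $Y$ supports a
$(1,q)$-Poincar\'e inequality, then $\dim_HY>n+1$.
\item $X$ is not quasisymmetric to any Ahlfors regular space that supports a
$(1,q)$-Poincar\'e inequality.
\end{enumerate}
\end{theorem}

\begin{proof}
The first assertion is Proposition~\ref{prop:PI}, and (1) is a special case of
Proposition~\ref{prop:obstruction}.

(2): Suppose that $\dim_HY\le n+1$. By Theorem~\ref{thm:rigid}, there are bi-Lipschitz equivalent weak
tangents $X'$ of $X$ and $Y'$ of $Y$. By Proposition~\ref{prop:tangents}(1), some measure makes $Y'$ a
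$q$-PI space. By Lemma~\ref{lem:similar}, a nonempty open subset of $Y'$ is bi-Lipschitz equivalent
to an open subset of $X$. This contradicts Proposition~\ref{prop:obstruction}.

(3): Suppose that $Y$ is such a space, and that it is Ahlfors $Q$-regular. By (2), we have
$Q>n+1>q$, so $Y$ is a compact $Q$-Loewner space. Theorem~\ref{thm:tyson}, applied to the
quasisymmetric map from $Y$ to $X$, gives $n+1\ge Q$, a contradiction.
\end{proof}

\begin{corollary}
For $1\le q<p<\infty$, there is a compact metric space that can be made into a $p$-PI space, but not
into a $q$-PI space, by a choice of measure. Moreover, for fixed $n$ the Loewner spaces $X_{n,q}$,
$1\le q<n$, are pairwise quasisymmetrically inequivalent, although they have the same dimension.
\end{corollary}

\begin{proof}
For the first claim, take $X_{n,q}$ with $n>q$. If $q<q'<n$, then $X_{n,q}$ is a $q'$-PI space of
dimension $n+1$. By Theorem~\ref{thm:main}(2), it is not quasisymmetric to $X_{n,q'}$.
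\end{proof}

The next example shows how the theory for $p=1$ breaks down for the natural measure. We follow the
notation of \cite{L}. Thus the perimeter is defined by relaxing $\int g_u\,d\mu$ over locally Lipschitz
functions, $\capa_1$ is the Newtonian $1$-capacity, and $\mathcal H$ is the codimension one Hausdorff
measure.

\begin{example}
Let $X=X_{2,1}$. This space is Ahlfors $3$-regular and supports a $(1,p)$-Poincar\'e inequality for
every $p>1$. By \eqref{eq:test} and Lemma~\ref{lem:thin}, for each fixed $j$ we have
\[
\int_X\Lip u_{j,l}\,d\mu\to0\quad\textrm{and}\quad u_{j,l}\to\omega_j\ \textrm{ in }L^1(X)
\quad\textrm{as }l\to\infty.
\]
Taking finite sums of products, and then using lower semicontinuity, we see that $I\times E$ has zero
perimeter for every Borel set $E\subset\Sigma$.

Let $S$ be the sheet on which all the coordinates $\omega_j$ are zero. The Lipschitz functions
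$\prod_{j\le k}(1-u_{j,l})$ equal $1$ on $S$. Letting $l\to\infty$ shows that $\capa_1(S)\le2^{-k}$, and
so $\capa_1(S)=0$. But $\mathcal H$ is comparable to the $2$-dimensional Hausdorff measure, so
$\mathcal H(S)>0$. Thus the equivalence between $\capa_1(A)=0$ and $\mathcal H(A)=0$, proved in
\cite{HaKi} under a $(1,1)$-Poincar\'e inequality, fails here.

The inclusion $N^{1,1}_0(D)\subset\BV_0(D)$ of \cite{L} fails as well. For $D:=X\setminus S$, the
function $\chi_D$ belongs to $N_0^{1,1}(D)$, while its approximate limit is $1$ at every point of $S$.
\end{example}

Theorem~\ref{thm:main} leaves open what can be achieved by increasing the dimension.

\begin{openproblem}
Is every compact Loewner space quasisymmetric to a space carrying a doubling measure that supports a
$(1,1)$-Poincar\'e inequality?
\end{openproblem}

\end{document}
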